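\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}

\title{A Local Lemma for Steiner Systems and Latin Squares\\ via Random Refinement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Erd\H os and Spencer showed that an $n\times n$ array has a Latin transversal if no symbol occurs in it more than $cn$ times. We prove the analogous statement for designs. Suppose that each $k$-subset of an $n$-set is in conflict with at most $c_kn^{k-2}$ others, the conflicts being otherwise arbitrary. Then, for every large admissible $n$, some Steiner system $S(2,k,n)$ has no two blocks in conflict. The same holds for transversal designs, and the bound is sharp up to the value of $c_k$. As an application, every $n\times n$ array in which no symbol occurs more than $\varepsilon n$ times can be partitioned into $n$ Latin transversals. Alon, Spencer and Tetali proved this in 1995 for $n$ a power of two and left the general case open.
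\end{abstract}

\section{Introduction}

The purpose of this paper is to construct exact designs that avoid an arbitrary system of pairwise conflicts of bounded degree.

The model for such a result is the theorem of Erd\H os and Spencer \cite{ES} on Latin transversals, whose constant was improved in \cite{BFPS}. That theorem concerns permutations. It has been extended to other spanning structures that can be altered by small switchings, see for instance \cite{CKPY}. A Steiner system or a Latin square need not admit any small switching. For these objects, the theory of conflict-free matchings \cite{DP,GJKKL} gives approximate designs under additional codegree conditions, and exact designs are known for particular forbidden configurations \cite{KSSS}.

The closest earlier work is by Alon, Spencer and Tetali \cite{AST}. They proved that if $n$ is a power of two and no symbol occurs more than $\varepsilon n$ times in an $n\times n$ array, then the array splits into $n$ Latin transversals. Such a partition is a Latin square avoiding conflicts of a special form. They were unable to treat all values of $n$, and to our knowledge the general case has remained open.

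Our main result, Theorem \ref{main}, allows any conflicts up to the optimal order of magnitude, for every block size and every large admissible order. It settles their problem as a special case. The proof has three ingredients:
\begin{itemize}
\item[(i)] classical recursive constructions, due to MacNeish \cite{Mc} and Wilson \cite{Wi}, which cut a complete graph into much smaller, almost complete pieces;
\item[(ii)] repeated random splitting controlled by the Lov\'asz Local Lemma, a technique used in \cite{Al,LMR,AST};
\item[(iii)] a last step in which the remaining conflicts of each piece are confined to a bounded set of vertices, which is then put in general position.
\end{itemize}
Ingredient (ii) stops working when the pieces have constant size, and many conflicts are still present at that point. Step (iii) removes them.

In Section 2 we collect the known facts that we need, describe the refinement and prove the main theorem. Section 3 contains the applications. Two technical statements are proved in the appendix.

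\section{Results}

Fix an integer $k\ge3$. Throughout, ``large'' means large in terms of $k$. Put
\[
\kappa=k(k-1),\qquad h=\kappa+1,\qquad \beta=\frac1{4h},\qquad \eta=\frac{\beta}{12k}.
\]
An integer $v$ is {\it admissible} if $k-1$ divides $v-1$ and $\kappa$ divides $v(v-1)$. This depends only on $v$ modulo $\kappa$.

A {\it clique} of a graph is a set of exactly $k$ pairwise adjacent vertices. A {\it design} on a graph is a family of cliques, called {\it blocks}, such that every edge lies in exactly one of them. A design on $K_n$ is a Steiner system $S(2,k,n)$, and it can exist only if $n$ is admissible. A design on the complete $k$-partite graph with parts of size $n$ is a transversal design $TD(k,n)$. Its parts are called {\it groups}. It is equivalent to $k-2$ mutually orthogonal Latin squares of order $n$.

We use the local lemma \cite{EL} in the following form, which is immediate from its symmetric version \cite[Chapter 5]{AS}.

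\begin{theorem}[{\bf Lov\'asz Local Lemma}]\label{LLL}
Consider finitely many events determined by independent random variables. Suppose that each event has probability at most $p$ and depends on at most $d$ variables, and that each variable affects at most $D$ events. If $epdD\le1$, then with positive probability none of the events occurs.
\end{theorem}

We also need three existence results. They are due, respectively, to MacNeish \cite{Mc}, to Chowla, Erd\H os and Straus \cite{CES}, and to Barber, K\"uhn, Lo and Osthus \cite{BKLO}.

\begin{theorem}\label{exist}
\begin{itemize}
\item[(a)] A $TD(u,g)$ exists if every prime power in the canonical factorization of $g$ is at least $u-1$.
\item[(b)] A $TD(k,v)$ exists for every large $v$.
\item[(c)] There is $\varepsilon_k>0$ such that, for large $v$, a graph on $v$ vertices has a design if its minimum degree is at least $(1-\varepsilon_k)v$, all its degrees are divisible by $k-1$, and its number of edges is divisible by $\binom k2$.
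\end{itemize}
\end{theorem}

We work with two types of graphs, which we call {\it pieces} of {\it order} $v$. Each has a distinguished set $H$ of vertices, its {\it hole}.
\begin{itemize}
\item A piece of type I is $K_v$, with $v$ admissible, minus the edges inside $H$. Here $|H|\in\{0,h\}$.
\item A piece of type II is the complete $k$-partite graph with parts of size $v$, minus the edges inside $H$. Here $H$ is empty or has one vertex in each part.
\end{itemize}
We regard a piece of type I as having a single part. In both types a piece has at most $kv$ vertices, its hole has at most $h$ vertices, and a clique contains at most one vertex of the hole.

Every piece of large order has a design. For type I this follows from Theorem \ref{exist}(c), because $v$ and $h$ are both admissible. For type II it follows from Theorem \ref{exist}(b), after deleting one block if $H\ne\emptyset$.

A {\it decomposition} of a piece is a partition of its edge set into pieces of the same type, whose parts lie in the corresponding parts of the given piece. The following proposition is proved in the appendix.

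\begin{proposition}\label{split}
Every piece of large order $v$ has a decomposition into pieces with orders in $[v^{\beta},v^{1-\beta}]$.
\end{proposition}

Now let $G$ be a piece. Suppose that some cliques of $G$ are declared {\it forbidden} and some unordered pairs of distinct cliques are declared to be {\it in conflict}. A design on $G$ is {\it good} if no block is forbidden and no two blocks are in conflict.

Given a decomposition of $G$, a clique is {\it live} if it is a clique of one of the pieces. That piece is unique. If its order is $v$, we give the clique $T$ the {\it weight}
\[
w(T)=v^{-(k-2)}.
\]
The weight of a family of live cliques is the sum of their weights. The decomposition has {\it scale} $N$ if all its pieces have orders in $[N^\beta,N]$. It has {\it load} at most $\lambda$ if each of the following families has weight at most $\lambda$:
\begin{itemize}
\item for each live clique $T$, the live cliques in conflict with $T$;
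\item for each edge, the forbidden live cliques that contain it.
\end{itemize}
At scale $N$ and load at most $1$, a live clique is in conflict with at most $N^{k-2}$ live cliques.

A {\it random refinement} of a decomposition is obtained as follows. For each piece $P$ fix a decomposition of $P$, its {\it template}, which may consist of $P$ alone. Let $\pi_P$ be a uniformly random permutation of $V(P)$ that preserves each part and fixes each vertex of the hole. These permutations are chosen independently, and $\pi_P$ is an automorphism of $P$. Replace $P$ by the pieces $\pi_P^{-1}(Q)$, where $Q$ runs over the template. A live clique {\it survives} if it is still live afterwards. We write $w'(T)$ for its new weight, with $w'(T)=0$ if it does not survive.

Our estimates all come from one computation. Let $P$ have order $v$, and let its template pieces have orders in $[b_-,b_+]$. Condition on the values of $\pi_P$ on a set $O$ that contains the hole, where $|O|+k\le r\le v/2$. We call the vertices of $O$ {\it exposed}. The image of an unexposed vertex is uniform among the unused vertices of its part. Hence, for a template piece $Q$ of order $b$ and any $l\le k$ unexposed vertices,
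\begin{equation}\label{land}
\PP(\text{all $l$ vertices are mapped into }V(Q))\le\Big(\frac b{v-r}\Big)^{l}.
\end{equation}
Let $T$ be a clique of $P$ with $j$ exposed vertices, and put $i=\max(j,2)$. Expose $i-j$ more of its vertices. Two exposed vertices of $T$ form an edge, whose image belongs to exactly one template piece $Q$. The clique can survive only if its other $k-i$ vertices are mapped into this $Q$. Therefore, under the original conditioning,
\begin{equation}\label{surv}
\PP(T\text{ survives})\le\Big(\frac{b_+}{v-r}\Big)^{k-i},
\qquad
\EE\,w'(T)\le\frac{1}{b_-^{\,i-2}\,(v-r)^{k-i}}.
\end{equation}

In the appendix we deduce the following tail bound. Suppose that $N$ is large and that all template pieces have order at least $N^{\beta/2}$. Then every family $\cA$ of live cliques with $w(\cA)\le1$ satisfies
\begin{equation}\label{tail}
\PP\big(w'(\cA)>w(\cA)+N^{-\eta}\big)\le\exp(-N^{\eta}).
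\end{equation}
No assumption is made on how the members of $\cA$ overlap. This bound allows us to lower the scale while hardly changing the load.

\begin{proposition}\label{step}
Let $N$ be large and $\lambda\le1$. If $G$ has a decomposition of scale $N$ and load at most $\lambda$, then it has one of scale $N^{1-\beta}$ and load at most $\lambda+N^{-\eta}$.
\end{proposition}

\noindent{\bf Proof.} Put $N'=N^{1-\beta}$. For a piece of order greater than $N'$ take the template given by Proposition \ref{split}. For every other piece take the trivial template. The random refinement then has scale $N'$, and $(N')^\beta\ge N^{\beta/2}$.

For each family in the definition of the load, consider the event that its new weight exceeds $\lambda+N^{-\eta}$. By (\ref{tail}) this event has probability at most $\exp(-N^\eta)$. It depends on at most $N^{k-2}$ permutations. A piece has at most $(kN)^k$ cliques and $(kN)^2$ edges, so its permutation affects at most $(kN)^kN^{k-2}+(kN)^2$ events. For large $N$, Theorem \ref{LLL} gives an outcome in which none of the events occurs. $\Box$

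\medskip
The next proposition finishes the construction once the load is polynomially small in the scale.

\begin{proposition}\label{last}
Let $N$ be large. If $G$ has a decomposition of scale $N$ and load at most $\lambda=3N^{-\eta}$, then $G$ has a good design.
\end{proposition}

\noindent{\bf Proof.} Put
\[
\ell=\lceil 6k/\eta\rceil,\qquad z=h+\ell(2k+h),\qquad z'=z+kz^2.
\]
Choose $m>2k^2(z')^4+h+3$ so large that every piece of order at least $m$ has a design and satisfies Proposition \ref{split}. Let $M=m^{1/\beta}$. All these numbers depend only on $k$, and we take $N$ large compared with them.

Starting from a piece $P$ of the given decomposition, apply Proposition \ref{split} for as long as some order exceeds $M$. This yields a template for $P$ with orders in $[m,M]$. Take the random refinement with these templates and call its pieces {\it atoms}.

\medskip\noindent{\it Step 1: confining the conflicts.}
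Fix a piece $P$, of order $v$, and a piece $Q$ of its template. A {\it record} is a pair $(T,T')$ such that $T$ is a clique of $P$ and one of the following holds: $T'=T$ and $T$ is forbidden, or $T'$ is a live clique in conflict with $T$. The record {\it occurs} if $\pi_P(T)$ is a clique of $Q$ and $T'$ survives. It is {\it fresh} for a vertex set $U$ in any of these three cases:
\begin{itemize}
\item[(a)] $T'=T$ and $|T\cap U|\le2$;
\item[(b)] $T'\ne T$ and $|T'\cap(U\cup T)|\le2$;
\item[(c)] $T'\ne T$, $|T'\cap U|\ge2$ and $|T\cap(U\cup T')|\le2$.
\end{itemize}
Given a sequence of records $(T_1,T_1'),(T_2,T_2'),\dots$, let $U_0$ be the hole of $P$. Let $U_i$ be the union of $U_{i-1}$, $T_i$, $T_i'$ and the hole of the piece of which $T_i'$ is a clique. The sequence is a {\it chain} if its $i$-th record is fresh for $U_{i-1}$ for every $i$. A chain occurs if all its records do. Note that $|U_i|\le z$ for $i\le\ell$. We claim that
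\begin{equation}\label{chain}
\PP(\text{some chain of length $\ell$ occurs})\le(C\lambda)^\ell,
\end{equation}
where $C$ depends only on $k$.

Fix a chain of length $i<\ell$ and put $U=U_i$. For each clique in the chain, condition on the images of its vertices under the permutation of its own piece. This determines whether the chain occurs. In $P$, and in every piece that has a clique in the chain, the exposed vertices lie in $U$. In any other piece only the hole is exposed, so its cliques have at most one exposed vertex. We bound the conditional expected number of occurring records that are fresh for $U$.

In case (a), fix $J=T\cap U$ and let $j=|J|\le2$. There are at most $(z+1)^2$ choices of $J$. At most $(kv)^{2-j}$ edges of $P$ contain $J$, and each lies in at most $\lambda v^{k-2}$ forbidden cliques of $P$. By (\ref{land}), each of these cliques with $T\cap U=J$ is mapped into $Q$ with probability at most $(2M/v)^{k-j}$. The contribution is at most $(z+1)^2k^2(2M)^k\lambda$.

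In case (b), fix $T$ and expose its vertices too. Each eligible $T'$ now has at most two exposed vertices. By (\ref{surv}) it survives with probability at most $(2M)^{k-2}w(T')$. The sum over $T'$ is at most $(2M)^{k}\lambda$. In every outcome at most $(kM)^k$ cliques $T$ are mapped to cliques of $Q$. The contribution is therefore at most $(kM)^k(2M)^k\lambda$.

In case (c) we sum in the opposite order. Fix $T'$ and expose its vertices. Each eligible $T$ has at most two exposed vertices, so it survives with probability at most $(2M)^{k-2}w(T)$. The sum over the cliques $T$ in conflict with $T'$ is at most $(2M)^k\lambda$. Each edge inside $U$ belongs to exactly one atom, so in every outcome at most $z^2(kM)^k$ surviving cliques have two vertices in $U$. The contribution is at most $z^2(kM)^k(2M)^k\lambda$.

Thus the expected number of occurring chains is multiplied by at most $C\lambda$ when the length grows by one. This proves (\ref{chain}).

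The event in (\ref{chain}) depends only on $\pi_P$ and on the permutations of the pieces having a clique in conflict with a clique of $P$. There are at most $d=1+(kN)^kN^{k-2}$ such permutations. Since conflict is symmetric and a template has at most $(kN)^2$ pieces, each permutation affects at most $D=d(kN)^2$ of these events. We have $dD=O(N^{4k})$ and $(C\lambda)^\ell=O(N^{-6k})$. By Theorem \ref{LLL} we can fix an outcome in which no chain of length $\ell$ occurs, for any $P$ and $Q$.

For each atom $A=\pi_P^{-1}(Q)$ take a longest occurring chain, possibly empty, and let $U_A$ be its final set. Then $|U_A|\le z$, and no occurring record is fresh for $U_A$. By (a),
\begin{equation}\label{forb}
|T\cap U_A|\ge3\quad\text{for every forbidden clique $T$ of $A$.}
\end{equation}
Next let $T$ be a clique of $A$ and let $T'$ be a clique of any atom, in conflict with $T$ and with $|T\cap T'|\le1$. Since (b) fails, $T'$ has at least two vertices in $U_A$. Since (c) also fails, we obtain
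\begin{equation}\label{conf}
|T'\cap U_A|\ge2\qquad\text{and}\qquad|T\cap(U_A\cup T')|\ge3.
\end{equation}

\noindent{\it Step 2: general position.}
We show that for every atom $A$ and every set $Z$ of at most $z'$ vertices there is a design on $A$ such that
\begin{itemize}
\item[(G1)] no block has three vertices in $Z$;
\item[(G2)] if two distinct blocks each have two vertices in $Z$, they have no common vertex outside $Z$.
\end{itemize}
We may assume $Z\subseteq V(A)$. Fix any design on $A$. Let $\sigma$ be a uniformly random permutation of $V(A)$ that preserves the parts and fixes each vertex of the hole. It suffices to show that (G1) and (G2) hold for $\sigma(Z)$ with positive probability.

Among three pairwise adjacent vertices of $Z$, choose one outside the hole and reveal its image last. It falls in the block through the other two images with probability at most $k/(m-h-3)$.

Distinct blocks share at most one vertex, so a failure of (G2) involves two disjoint edges $f$ and $\{x,y\}$ inside $Z$. We may take $y$ outside the hole. Reveal $\sigma$ on $f\cup\{x\}$. For a failure, $\sigma(y)$ must lie in a block joining $\sigma(x)$ to a vertex, other than $\sigma(x)$, of the block through $\sigma(f)$. This has probability at most $k^2/(m-h-3)$.

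The total probability of failure is at most $2k^2(z')^4/(m-h-3)<1$.

\medskip\noindent{\it Step 3: choosing the blocks.}
Treat the atoms one at a time. When we reach $A$, let $Z$ be the union of $U_A$ and all previously chosen blocks with at least two vertices in $U_A$. These blocks are edge-disjoint, so there are at most $z^2$ of them, and $|Z|\le z'$. Choose a design on $A$ as in Step 2. The union of the chosen designs is a design on $G$.

By (\ref{forb}) and (G1), no block is forbidden. Suppose that blocks $T$ and $T'$ are in conflict, and that the atom $A$ of $T$ was treated no earlier than that of $T'$. As $|T\cap T'|\le1$, (\ref{conf}) holds. If $T'$ belongs to an earlier atom, then $T'\subseteq Z$, so $T$ has three vertices in $Z$, contrary to (G1). If $T'$ belongs to $A$, then by (\ref{conf}) both blocks have two vertices in $U_A\subseteq Z$. By (G1), the third vertex of $T\cap(U_A\cup T')$ lies outside $Z$, and hence in $T'$. This contradicts (G2). So the design is good. $\Box$

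\medskip
Combining Propositions \ref{step} and \ref{last} gives our main result.

\begin{theorem}[{\bf Local lemma for designs}]\label{main}
For every $k\ge3$ there are $c_k>0$ and $n_k$ with the following property. Let $n\ge n_k$, and let $G$ be either $K_n$ with $n$ admissible or the complete $k$-partite graph with parts of size $n$. Suppose that every clique of $G$ is in conflict with at most $c_kn^{k-2}$ others, and that every edge lies in at most $c_kn^{k-2}$ forbidden cliques. Then $G$ has a design in which no block is forbidden and no two blocks are in conflict.
\end{theorem}

\noindent{\bf Proof.} Choose $n_k$ so that Propositions \ref{step} and \ref{last} hold for all $N\ge\sqrt{n_k}$ and so that $n_k^{\beta\eta}\ge3$. Put $c_k=n_k^{-\eta}$. Let $N_0=n$ and $N_{i+1}=N_i^{1-\beta}$, and let $t$ be the first index with $N_t<n_k$. Then $N_t\ge\sqrt{n_k}$. For $i<t$ we have $N_{i+1}^{-\eta}=N_i^{\beta\eta}N_i^{-\eta}\ge3N_i^{-\eta}$. Hence
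\[
c_k+\sum_{i<t}N_i^{-\eta}\le3n_k^{-\eta}\le\min\big(1,\,3N_t^{-\eta}\big).
\]
The decomposition consisting of $G$ alone has scale $N_0$ and load at most $c_k$. After $t$ applications of Proposition \ref{step} we have one of scale $N_t$ and load at most $3N_t^{-\eta}$. Now apply Proposition \ref{last}. $\Box$

\medskip
\noindent{\bf Remark.} The order $n^{k-2}$ is best possible in both hypotheses. For the second, forbid all cliques through one edge. For the first, take two disjoint edges $f$ and $f'$ that lie in no common clique of $G$, or, when $G=K_n$, forbid the $O(n^{k-4})$ cliques that contain both. Then put every clique through $f$ in conflict with every other clique through $f'$. The case with forbidden cliques but no conflicts was known, see \cite{ACO} for Latin squares and \cite{Ke} for Steiner systems.

The constant $c_k$ that we obtain is very small, and we do not determine its best value. Our proof also does not cover Steiner systems $S(t,k,n)$ with $t\ge3$, for which we have no analogue of Proposition \ref{split}.

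\section{Applications}

\noindent\underline{\it Application 1: Partitions into Latin transversals}.
\medskip

A {\it Latin transversal} of an $n\times n$ array $A=(a_{ij})$ is a set of $n$ cells, one in each row and each column, that carry distinct symbols. A Latin square $L$ is {\it orthogonal} to $A$ if the $n^2$ pairs $(a_{ij},L_{ij})$ are distinct. This says exactly that the $n$ symbol classes of $L$ partition $A$ into Latin transversals.

\begin{proposition}
For every $t\ge1$ there is $\varepsilon>0$ such that the following holds for all $n$. If no symbol occurs more than $\varepsilon n$ times in an $n\times n$ array $A$, then there are $t$ mutually orthogonal Latin squares, each orthogonal to $A$. In particular, $A$ can be partitioned into $n$ Latin transversals.
\end{proposition}

\noindent{\bf Proof.} Let $k=t+2$ and $\varepsilon=\min(c_k/t,1/n_k)$. The hypothesis forces $\varepsilon n\ge1$, so $n\ge n_k$. Write the cliques of the complete $k$-partite graph as tuples $(i,j,s_1,\dots,s_t)$. Put such a tuple in conflict with $(i',j',s_1',\dots,s_t')$ if $(i,j)\ne(i',j')$, $a_{ij}=a_{i'j'}$ and $s_l=s_l'$ for some $l$. Each tuple has at most $\varepsilon n\cdot t\,n^{t-1}\le c_kn^{k-2}$ conflicts. Theorem \ref{main} gives a good design. It has exactly one block for each cell $(i,j)$, and the coordinates $s_1,\dots,s_t$ of these blocks define the required squares. $\Box$

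\medskip
For $t=1$ and $n$ a power of two this is the theorem of \cite{AST}. For arrays with no repeated symbol in any row or column, partitions of almost all cells into Latin transversals were obtained in \cite{MPS}, under a weaker bound on the multiplicities.

\bigskip
\noindent\underline{\it Application 2: Rainbow Steiner systems}.
\medskip

Suppose that the $k$-subsets of an $n$-set are coloured. A Steiner system is {\it rainbow} if its blocks have distinct colours. It is {\it properly coloured} if any two intersecting blocks have distinct colours.

\begin{proposition}
Let $n\ge n_k$ be admissible.
\begin{itemize}
\item[(a)] If each colour is used at most $c_kn^{k-2}$ times, then there are at least $c_kn^{k-2}$ rainbow systems $S(2,k,n)$, no two of which share a block.
\item[(b)] If each point lies in at most $c_kn^{k-2}/k$ sets of any one colour, then there is a properly coloured $S(2,k,n)$.
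\end{itemize}
\end{proposition}

\noindent{\bf Proof.} For (a), put two sets in conflict when they have the same colour. Apply Theorem \ref{main} repeatedly, each time forbidding the blocks already used. After $s$ systems have been chosen, every edge lies in exactly $s$ forbidden cliques, so we can continue while $s\le c_kn^{k-2}$. For (b), put two sets in conflict when they intersect and have the same colour. $\Box$

\medskip
Both bounds are sharp up to a constant factor. A Steiner system has $n(n-1)/\kappa$ blocks. A balanced colouring with one colour fewer than this has no rainbow system, and it uses each colour $(1+o(1))n^{k-2}/(k-2)!$ times. For (b), colour the sets through one point evenly with $(n-1)/(k-1)-1$ colours, and give every other set a colour of its own.

\bigskip
\noindent\underline{\it Application 3: Latin squares inside a cube}.
\medskip

A Latin square selects one cell from each axis-parallel line of an $n\times n\times n$ array, just as a permutation does in a square array. The following is therefore the three-dimensional form of the Erd\H os--Spencer theorem.

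\begin{proposition}
There is $c>0$ with the following property. If no symbol occurs more than $cn$ times in an $n\times n\times n$ array $(a_{ijs})$, then there is a Latin square $L$ for which the $n^2$ symbols $a_{ijL_{ij}}$ are distinct.
\end{proposition}

\noindent{\bf Proof.} Take $c=\min(c_3,1/n_3)$, so that the hypothesis forces $n\ge n_3$. Apply Theorem \ref{main} to the complete tripartite graph, with two cells in conflict when they carry the same symbol. $\Box$

\medskip
The bound $cn$ cannot be replaced by $n+1$, since for $n\ge2$ the array could then be filled with only $n^2-1$ symbols.

\section*{Appendix. Proofs of Proposition \ref{split} and bound (\ref{tail})}

\noindent{\bf Proof of Proposition \ref{split} for type I.}
Put $\alpha=2\beta=1/(2h)$. Let $d\in\{2,\dots,h\}$ be congruent to $v$ modulo $\kappa$. Admissibility gives $d^2\equiv d\pmod\kappa$, so every positive power of $d$ is congruent to $v$. Let $g=d^{\,p}$ be the largest power of $d$ that does not exceed $v^{1-\alpha}$. Then $g>v^{1-\alpha}/h$.

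Choose $u\equiv1\pmod\kappa$ with $ug\le v<(u+\kappa)g$. Then
\[
v^\alpha-\kappa<u\le hv^\alpha,\qquad v=ug+\kappa x\quad\text{for some integer }0\le x<g.
\]
Each prime power in the factorization of $g$ is at least $2^p$, and $2^p\ge g^{1/h}\ge\frac12v^{(1-\alpha)/h}$. Since $(1-\alpha)/h>\alpha$, this exceeds $u$ for large $v$. By Theorem \ref{exist}(a) there is a $TD(u,g)$.

Replace each of $x$ points in its last group by $h$ copies. There are now $ug+\kappa x=v$ points. Identify them with the vertices of the given piece so that its hole lies in the first group. We use the following pieces.
\begin{itemize}
\item Each group spans a piece of order $g$ or $g+\kappa x$. The first inherits the given hole and the others have none. These orders are congruent to $v$, hence admissible.
\item A block of the $TD(u,g)$ with no replaced point spans a complete graph of order $u$.
\item A block with a replaced point gives a piece of order $u+\kappa$, whose hole consists of the $h$ copies of that point.
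\end{itemize}
The orders $u$ and $u+\kappa$ are congruent to $1$, hence admissible. An edge inside a group belongs only to the piece of that group. An edge between two groups belongs only to the piece of the unique block through the corresponding points. For large $v$ all orders lie between $v^\alpha-\kappa$ and $hv^{1-\alpha}$, and so in $[v^\beta,v^{1-\beta}]$. $\Box$

\medskip
\noindent{\bf Proof of Proposition \ref{split} for type II.}
We use Wilson's construction \cite{Wi}. Let $u=\lceil v^{1/3}\rceil$. Choose $g\equiv1\pmod{k!}$ such that $x=v-ug$ satisfies $u\le x<(k!+1)u$. For large $v$ we have $x\le g$. All prime factors of $g$ exceed $k$, so there is a $TD(k+1,g)$, with groups $G_1,\dots,G_{k+1}$.

Choose $X\subseteq G_{k+1}$ with $|X|=x$. Identify the $i$-th part of the given piece with
\[
\big(G_i\times\{1,\dots,u\}\big)\cup\big(X\times\{i\}\big),
\]
in such a way that the hole lies in the sets $X\times\{i\}$. These $k$ sets span one piece, of order $x$, which inherits the hole.

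For each block $(a_1,\dots,a_{k+1})$, take the piece with parts $\{a_i\}\times\{1,\dots,u\}$, $1\le i\le k$. If $a_{k+1}\in X$, add the vertex $(a_{k+1},i)$ to its $i$-th part for each $i$, and let the $k$ added vertices be its hole. Two points in different groups lie in exactly one block, so every edge is covered exactly once. The orders $u$, $u+1$ and $x$ lie in $[v^\beta,v^{1-\beta}]$ for large $v$. $\Box$

\medskip
\noindent{\bf Proof of (\ref{tail}).}
We bound a high moment by adding one clique at a time, as in \cite{JOR}. Put
\[
Y=w'(\cA),\qquad s=\lceil N^{3\eta}\rceil,\qquad r=h+ks,\qquad b=N^{\beta/2},\qquad \delta=\tfrac13N^{-\eta}.
\]
Every piece has order at least $b$, and $r\le b/(2k)$ for large $N$.

Fix $T_1,\dots,T_i\in\cA$ with $i<s$, repetitions allowed. Condition on the images of the vertices of each $T_l$ under the permutation of its own piece. This determines $w'(T_1),\dots,w'(T_i)$. We split $\cA$ according to the number $j$ of exposed vertices of a clique, counting vertices of the hole as exposed.

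Suppose $j\le2$, and let $v$ be the order of the piece of $T$. By (\ref{surv}) the conditional expectation of $w'(T)$ is at most
\[
(v-r)^{-(k-2)}\le(1+2kr/b)\,w(T).
\]
These cliques contribute at most $w(\cA)+2kr/b$ in total.

A clique has at most one vertex in the hole. So cliques with $j\ge3$ occur only in the at most $s$ pieces to which $T_1,\dots,T_i$ belong. Such a piece, of order $v$, has at most $r^j(kv)^{k-j}$ cliques with exactly $j$ exposed vertices. By (\ref{surv}) each contributes at most $b^{-1}(2/v)^{k-j}$. Summing over $j$ and over the pieces gives at most $sk(2kr)^k/b$.

Since $3\eta(k+1)\le4k\eta=\beta/3$, the two error terms add up to $O(s^{k+1}/b)=O(N^{-\beta/6})$. For large $N$ this is at most $\delta$. Hence the conditional expectation of $Y$ is at most $w(\cA)+\delta$, and
\[
\EE\,Y^{i+1}=\sum_{T_1,\dots,T_i\in\cA}\EE\big[w'(T_1)\cdots w'(T_i)\,Y\big]\le\big(w(\cA)+\delta\big)\,\EE\,Y^i.
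\]
Thus $\EE\,Y^s\le(w(\cA)+\delta)^s$. As $w(\cA)\le1$, we have $(1+\delta)(w(\cA)+\delta)\le w(\cA)+3\delta$. Markov's inequality now gives, for large $N$,
\[
\PP\big(Y>w(\cA)+3\delta\big)\le(1+\delta)^{-s}\le\exp(-\delta s/2)\le\exp(-N^\eta).\qquad\Box
\]

\end{document}
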